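# Axis-parallel squares in dense sets: iterated-logarithmic bounds for all planar four-point patterns

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a subset of $[N]^2$ containing no axis-parallel square has density $O((\log_{10}N)^{-c})$, where $\log_{10}$ is the ten-fold iterated logarithm. The same holds for every four-point pattern in $\mathbb Z^2$. The main ingredient is an inverse theorem for the box norm in the three linearly dependent directions $(1,0),(0,1),(1,1)$.

## 1. Introduction

Write $[N]=\{1,\dots,N\}$, and write $\exp_k$ and $\log_k$ for $k$-fold iterates. A *copy* of a finite set $P\subset\mathbb Z^2$ is a set $p+dP$ with $d$ a nonzero integer. Furstenberg and Katznelson [FK] proved that a subset of $[N]^2$ with no copy of $P$ has density $o(1)$. Gowers [G1] asked for a *reasonable* bound, meaning one that saves a fixed iterated logarithm. Graham [Gra] asked about the square in particular.

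**Previous results.** For the three-point corner, Shkredov [Shk] proved the first reasonable bound. Lacey and McClain [LM] sharpened it over $\mathbb F_2^n$. Jaber, Liu, Lovett, Ostuni and Sawhney [JLLOS] obtained a quasipolynomial bound.

For four points, the following is known.

- For squares, hypergraph regularity [So, G2, NRS] gives bounds of inverse Ackermann type. A recent preprint of Shelah [She] gives general bounds in the Grzegorczyk class $\mathcal E^5$. Neither has fixed exponential height.
- Peluse [Pe] proved a reasonable bound for the L-shape $\{(0,0),(0,1),(0,2),(1,0)\}$ in $\mathbb F_p^n\times\mathbb F_p^n$.
- Reasonable bounds are known for squares that may be tilted [Pr], and for the colouring problem [JLLOS].

To my knowledge, no reasonable density bound was known for any non-collinear four-point pattern in $\mathbb Z^2$.

**Theorem 1.** *For every four-element set $P\subset\mathbb Z^2$ there is a constant $C$ with the following property. If $0<\alpha<1/2$ and $N\ge\exp_{10}(\alpha^{-C})$, then every $A\subset[N]^2$ with $|A|\ge\alpha N^2$ contains a copy of $P$.*

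*In particular, a set with no square $(x,y),(x+d,y),(x,y+d),(x+d,y+d)$, $d\ne0$, has size $O(N^2(\log_{10}N)^{-c})$.*

The obstacle for squares, identified in [Pe] and [Mi], is the directional norm
$$\|f\|^8=\mathbb E_{p,h_1,h_2,h_3}\,\Delta_{(h_1,0)}\Delta_{(0,h_2)}\Delta_{(h_3,h_3)}f(p),\qquad \Delta_vf(p)=\overline{f(p)}f(p+v).$$
Austin [Au] studied the extremal and near-extremal cases of such norms. Milićević [Mi] proved inverse theorems for a different family of directional norms. We prove a local inverse theorem for this norm, assuming only that it is bounded away from zero.

Let $G=\mathbb Z/N\mathbb Z$ with $N$ prime. Call a function *bounded* if its modulus is at most 1. For $f:G^2\to\mathbb C$, an integer $q$ and a finite nonempty $\Omega\subset\mathbb Z^2$, put
$$[f]_{q,\Omega}=\mathbb E_{p\in G^2}\sup_{a,b,c}\Big|\mathbb E_{(i,j)\in\Omega}f\big(p+q(i,j)\big)\,a(i)\,b(j)\,c(i-j)\Big|,$$
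where the supremum is over bounded $a,b,c:\mathbb Z\to\mathbb C$.

**Theorem 2.** *There is an absolute constant $C$ such that the following holds. Let $0<\eta<1/2$, $K=\exp_3(\eta^{-C})$ and $N\ge\exp(K^2)$. Suppose that $f,a_h,b_h$ are bounded and*
$$\big|\mathbb E_{h,x,y}\,\overline{f(x,y)}\,f(x+h,y+h)\,a_h(x)\,b_h(y)\big|\ge\eta. \tag{1}$$
*Then there are integers $M\ge N^{1/K}$ and $1\le q\le N/M^3$ such that $[f]_{q,\Omega}\ge1/K$ for every nonempty $\Omega\subset[-M,M]^2$.*

If $\|f\|^8\ge\eta$, then (1) holds for suitable $a_h,b_h$: for each $h$, fix one vertex in the box norm of $\Delta_{(h,h)}f$.

**Method.** From (1) we build matrix-valued weighted shifts that form an approximate group. We pass to a part of it that is approximately a central extension of a long progression, and then split the extension. The construction is a finitary analogue of the finite-rank modules of Furstenberg and Zimmer. It uses path counting as in the Balog–Szemerédi–Gowers theorem, self-correction as in [BLR], and averaging as in [Ka].

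Theorem 1 then follows by a density increment on product sets, in the manner of Shkredov. We apply Theorem 2 only inside a regularity lemma, whose complexity is discarded after each step, so no relative inverse theorem is needed. A related energy increment on grids, for three-point patterns, appears in [SW]. Three-dimensional corners and patterns with five or more points are not covered.

**Quoted results.** Besides standard facts about Bohr sets and Bogolyubov's lemma [TV, Ch. 4], we use the following. Here $n$ is prime and $\mathbb Z_n=\mathbb Z/n\mathbb Z$.

**(A)** [GW, Thm 2.3] If $\psi_1,\dots,\psi_m$, $m\le25$, are pairwise linearly independent linear forms on $\mathbb Z_n^t$ and the $g_j$ are bounded, then $|\mathbb E\prod_j g_j(\psi_j)|\le\min_j\|g_j\|_{U^{24}}$.

**(B)** (A weak form of [G1, Thm 18.1].) Let $g:\mathbb Z_n\to[-1,1]$ have $\|g\|_{U^{24}}\ge\zeta$, where $\zeta<1/2$. Put $\gamma=\exp(-\zeta^{-C})$ and suppose $n\ge\exp(\gamma^{-2})$. Then $\mathbb Z_n$ has a partition into at most $n^{1-\gamma}$ progressions $I$ with $\sum_I|\sum_{z\in I}g(z)|\ge\gamma n$. (The statement for balanced functions of sets implies this one by random rounding.)

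**(C)** [Bl] Fix distinct integers $t_1=0,t_2,t_3$ with $\gcd(t_2,t_3)=1$. If $\beta<1/2$ and $k\ge\exp(\beta^{-C})$, then every subset of $[k]$ of density at least $\beta$ contains $\{x+t_iy:i=1,2,3\}$ for some integers $x$ and $y\ne0$.

## 2. Two stability lemmas

For a matrix, $\|\cdot\|$ is the Hilbert–Schmidt norm. On $\mathbb R/\mathbb Z$ it is the distance to $0$.

**Lemma 3.** *Let $X,X'$ be independent, identically distributed $n\times n$ unitary matrices taking finitely many values, with $\mathbb E\|[X,X']\|\le\delta$. Then in some orthonormal basis the expected distance from $X$ to the diagonal unitaries is $O(n^2\sqrt\delta)$.*

*Proof.* Let $H$ be $(X+X^*)/2$ or $(X-X^*)/2i$, with equal probability, and let $H'$ be an independent copy. Then $\mathbb E\|[H,H']\|\le\delta$.

For an orthogonal decomposition $\mathcal P$ of $\mathbb C^n$, let $H_{\mathcal P}$ be the block-diagonal part of $H$. Let $s(H_{\mathcal P})$ be the largest diameter of the spectrum of a block. Put $\theta=3n^{3/2}\sqrt\delta$. Starting from the trivial decomposition, we refine $\mathcal P$ while keeping $\mathbb E\|[H_{\mathcal P},H'_{\mathcal P}]\|\le2\delta$.

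Suppose $\mathbb E\,s(H_{\mathcal P})>\theta$. Then some value $H^0$ has $s=s(H^0_{\mathcal P})>0$ and $\mathbb E\|[H^0_{\mathcal P},H_{\mathcal P}]\|\le2\delta s/\theta$. Split a block at a spectral gap of $H^0_{\mathcal P}$ of length at least $s/n$, obtaining $\mathcal P'$. The difference $R=H_{\mathcal P}-H_{\mathcal P'}$ satisfies $\mathbb E\|R\|\le2n\delta/\theta$. Also
$$[H_{\mathcal P},H'_{\mathcal P}]_{\mathcal P'}=[H_{\mathcal P'},H'_{\mathcal P'}]+[R,R']_{\mathcal P'}.$$
So the expected norm of the commutator grows by at most $2(2n\delta/\theta)^2\le\delta/n$. There are fewer than $n$ splits, so it stays below $2\delta$.

At the end $\mathbb E\,s(H_{\mathcal P})\le\theta$. In a basis adapted to $\mathcal P$, the off-diagonal part of $H$ then has expected norm at most $2n^2\delta/\theta+\sqrt n\,\theta=O(n^2\sqrt\delta)$. The same follows for $X$. Finally, $1-|X_{aa}|$ is at most the norm of the off-diagonal part of row $a$. ∎

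For functions on the positive integers, write
$$\partial\gamma(j,k)=\gamma(j)+\gamma(k)-\gamma(j+k),\qquad \partial c(i,j,k)=c(j,k)-c(i+j,k)+c(i,j+k)-c(i,j).$$
For $L\ge2$, let $\nu_L$ be the following law on triples $(t,j,k)$. The coordinates are independent, and $t$ is uniform on $[L^3]$. Each of $j,k$ follows the equal mixture of the uniform laws on $[2L]$ and $[L^2]$.

**Lemma 4.** *Let $c:\mathbb N^2\to\mathbb R/\mathbb Z$ satisfy $\mathbb E_{\nu_L}\|\partial c\|\le\delta$, where $\delta\ge1/L$. Then some $\gamma:\mathbb N\to\mathbb R/\mathbb Z$ has $\mathbb E_{j,k\in[L]}\|c(j,k)-\partial\gamma(j,k)\|=O(\delta)$.*

*Proof.* We may assume that $\delta$ is small. Let $Ta(t)=a(t+1)$ and $|a|_*=\min_\theta\mathbb E_{t\in[L^3]}\|a(t)-\theta\|$. Shifts by $O(L^2)$ change averages over $[L^3]$ by $O(\delta)$.

Put $a_k(t)=c(t,k)$ and $D_{j,k}=a_j+T^ja_k-a_{j+k}$. Then $\partial c(t,j,k)=c(j,k)-D_{j,k}(t)$. So $|D_{j,k}|_*$ has mean $O(\delta)$ when each of $j,k$ ranges over either $[2L]$ or $[L^2]$.

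*Making the error uniform.* For $k\le10L$ put $b_{k,s}=a_{k+s}-T^ka_s$. Then
$$b_{k,s+s'}-b_{k,s}=T^kD_{s,s'}-D_{k+s,s'}.$$
Average over $s,s'\in[L^2]$, noting that the law of $k+s$ is $O(1/L)$-close to that of $s$. By symmetry in $s,s'$, we get $\mathbb E|b_{k,s}-b_{k,s'}|_*=O(\delta)$. Fixing a suitable $s'$ gives, for *every* $k\le10L$, a function $b_k$ with $\mathbb E_s|b_k-b_{k,s}|_*=O(\delta)$.

Since $b_{j,k+s}+T^jb_{k,s}=b_{j+k,s}$, the function $B_{j,k}=b_j+T^jb_k-b_{j+k}$ has $|B_{j,k}|_*=O(\delta)$ whenever $j+k\le10L$. Let $c'(j,k)$ be the minimizing constant. The identity
$$T^iB_{j,k}-B_{i+j,k}+B_{i,j+k}-B_{i,j}=0$$
gives $\|\partial c'(i,j,k)\|=O(\delta)$ for all $i+j+k\le10L$.

Moreover $|a_k-b_k|_*\le\mathbb E_s|D_{k,s}|_*+O(\delta)$. If $\theta(k)$ is the minimizing constant here, then $\mathbb E_{j,k\in[L]}\|c-c'-\partial\theta\|=O(\delta)$. So it remains to treat $c'$.

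*Integrating.* Lift $\partial c'$ to a real function $\omega=O(\delta)$. Then
$$\omega(i,j,k)-\omega(s+i,j,k)+\omega(s,i+j,k)-\omega(s,i,j+k)+\omega(s,i,j)=0,$$
because the left side is an integer of size $O(\delta)$. Put $\beta(j,k)=\mathbb E_{s\in[L]}\omega(s,j,k)=O(\delta)$. Taking $i=1$ and averaging over $s\in[L]$ gives $\|\partial(c'-\beta)(1,j,k)\|=O(\delta/L)$ for $j,k\in[L]$.

Define $\gamma$ recursively so that $c''=c'-\beta-\partial\gamma$ satisfies $c''(1,j)=0$ for $j\le2L$. Then
$$\|c''(j,k)-c''(j+1,k)\|=\|\partial c''(1,j,k)\|=O(\delta/L).$$
Hence $\|c''\|=O(\delta)$ on $[L]^2$. ∎

## 3. Proof of Theorem 2

Put $r=4/\eta^2$ and $\varepsilon=r^{-C_0}$, where $C_0$ is a large absolute constant. Implied constants do not depend on $C_0$. We write $X\approx Y$ if the relevant $L^2$ distance is at most $r^{O(1)}\varepsilon$. Every chain of such approximations below has bounded length. The symbols $K_1,K_2,\dots$ denote quantities at most $\exp_2(\varepsilon^{-O(1)})$. Let $e=(1,1)$.

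### Step 1. A low-dimensional space on each diagonal

For $u\in G$ let $f_u(y)=f(u+y,y)$. Kernels act on $L^2(G)$ by $(T\phi)(y)=\mathbb E_{y'}T(y,y')\phi(y')$. Put
$$A_u(y,y')=a_{y'-y}(u+y)\,b_{y'-y}(y),\qquad B_u=A_u^*A_u.$$
By (1), $|\mathbb E_u\langle A_uf_u,f_u\rangle|\ge\eta$, so $\mathbb E_u\langle B_uf_u,f_u\rangle\ge4/r$. The operator $B_u$ is positive semidefinite, with bounded kernel and trace at most 1.

By averaging, choose $\tau\in[1/r,2/r]$ so that $B_u$ has an eigenvalue within $\varepsilon^2$ of $\tau$ for at most a $4r^2\varepsilon^2$ fraction of $u$. Call these $u$ exceptional. Let $\Pi_u$ be the projection onto the span $E_u$ of the eigenvectors with eigenvalue greater than $\tau$. From $\Pi_u\le rB_u$ and $B_u\le\Pi_u+\tau I$ we obtain
$$\dim E_u\le r,\qquad|\Pi_u(y,y')|\le r,\qquad\mathbb E_u\|\Pi_uf_u\|_2^2\ge2/r. \tag{2}$$

**Claim 1.** *For each $s,s'\in G$, the functions $x\mapsto\Pi_{x-y}(y+s,y+s')$, indexed by $y\in G$, fall into $K_1$ classes, with any two members of a class $\approx$ each other.*

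Let $\Phi$ be a polynomial with $0\le\Phi(\lambda)\le r\lambda$ on $[0,1]$ and
$$|\Phi(\lambda)-1_{\lambda>\tau}|\le\varepsilon\lambda\qquad(\lambda\in[0,1],\ |\lambda-\tau|>\varepsilon^2).$$
We can take $\Phi(\lambda)/\lambda$ to be a Bernstein polynomial of a Lipschitz modification of $1_{\lambda>\tau}/\lambda$. Then the absolute values of the coefficients of $\Phi$ sum to some $R\le\exp(\varepsilon^{-O(1)})$.

If $|\varphi(\lambda)|\le c\lambda$ on the spectrum of $B_u$, then the kernel of $\varphi(B_u)$ is at most $c$ in modulus, by the spectral expansion and Cauchy–Schwarz. So the kernels of $\Pi_u$ and $\Phi(B_u)$ differ by at most $\varepsilon$ for non-exceptional $u$, and by at most $2r$ always. It therefore suffices to prove the claim for $\Phi(B_u)$.

Expand $B_{x-y}^n(y+s,y+s')$ as an average over intermediate points $y+t$. Every factor has the form $a_{t'-t}(x+t)b_{t'-t}(y+t)$ or its conjugate. Hence
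$$\Phi(B_{x-y})(y+s,y+s')=R\,\mathbb E_\omega\,\tilde a_\omega(x)\tilde b_\omega(y)$$
with bounded $\tilde a_\omega,\tilde b_\omega$ and $\omega$ in some probability space. So all these functions of $x$ lie in the image of the unit ball under an operator of Hilbert–Schmidt norm at most $R$. That image lies within $\varepsilon$ of a ball of radius $R$ and dimension at most $R^2/\varepsilon^2$. A net of this ball proves Claim 1.

### Step 2. Weighted shifts

For $p=(u+y,y)$, let $w(p)\in E_u$ satisfy $\phi(y)=\langle\phi,w(p)\rangle$ for all $\phi\in E_u$. Then $|w(p)|^2\le r$ and $\mathbb E_s\,w(p+se)w(p+se)^*=I$. Inner products of these vectors are entries of $\Pi_u$.

Let $m=\lceil\varepsilon^{-2}\rceil$, and let $V(p):\mathbb C^m\to E_u$ have columns $m^{-1/2}w(p+s_ie)$. By a variance computation, we can fix $s_1,\dots,s_m\in G$ with
$$\mathbb E_p\|V(p)V(p)^*-I\|^2\le r^2\varepsilon^2.$$
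Put $\phi_u=\Pi_uf_u$, $F(p)=\langle\phi_u,w(p)\rangle$ and $\Theta(p)=V(p)^*w(p)$. Then $|F|\le\sqrt r$, and $\mathbb Ef\overline F\ge2/r$ by (2).

Consider operators between the spaces $\bigoplus_{u\in G}E_u$ and $\bigoplus_{x\in G}\mathbb C^m$. Say that $T$ has *degree* $h$ if $(T\psi)(t)=T(t)\psi(t+h)$ for some matrices $T(t)$. Degrees add under composition. We measure such operators by $\|T\|_2^2=\mathbb E_t\|T(t)\|^2$. All our operators have operator norm $r^{O(1)}$, so $\approx$ is preserved under multiplication on either side and under adjoints.

Let $V_y:\bigoplus_x\mathbb C^m\to\bigoplus_uE_u$ be the operator of degree $y$ with $V_y(u)=V(u+y,y)$. Then
$$(V_y^*V_{y+s})(x)=V(x,y)^*V(x+s,y+s),$$
and this matrix has entries $m^{-1}\Pi_{x-y}(y+s_i,y+s+s_j)$. Applying Claim 1 to each entry gives a colouring of $G^2$ with $K_2$ colours such that
$$z-y=z'-y',\quad\operatorname{col}(y,z)=\operatorname{col}(y',z')\quad\Longrightarrow\quad V_y^*V_z\approx V_{y'}^*V_{z'}. \tag{3}$$
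Claim 1 applies in the same way to the functions $\Theta(\cdot,y)$.

At least an $r^{-3/2}$ fraction of $y$ satisfy
$$\operatorname{Re}\mathbb E_xf(x,y)\overline{F(x,y)}\ge1/r. \tag{4}$$
By Markov's inequality, at least half of these also have $V_yV_y^*\approx I$. Among them, choose a set $Y_1$ of density at least $1/K_3$ on which $\operatorname{col}(y,y)$ is constant and $\Theta(\cdot,y)\approx\Theta_0$, for a fixed function $\Theta_0$ with $|\Theta_0|\le r$. For $y,z\in Y_1$ we then have
$$V_yV_y^*\approx I,\qquad V_yV_z^*V_z\approx V_y,\qquad F(x,y)\approx\langle\phi_{x-y},V(x,y)\Theta_0(x)\rangle, \tag{5}$$
where the last relation is between functions of $x$.

### Step 3. An approximate group

By Cauchy–Schwarz, at least $|Y_1|^4/(K_2N)$ quadruples in $Y_1^4$ satisfy the hypothesis of (3). For each of them, multiply the conclusion on the left by $V_y$ and on the right by $V_{z'}^*$. This gives $V_zV_{z'}^*\approx V_yV_{y'}^*$.

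Fix a popular value $y'=y_0$. We obtain a set $Y_2\subset Y_1$ of density at least $1/K_4$ with the following property. For each $y\in Y_2$, the operator
$$g_y=V_yV_{y_0}^*$$
is $\approx V_zV_{z'}^*$ for at least $N/K_4$ pairs $(z,z')$ with $z-z'=\deg g_y=y-y_0$. The adjoint $g_y^*$ has the corresponding property. By (5), $g_yg_y^*\approx g_y^*g_y\approx I$.

A *word* is a product of letters $g_y$ and $g_y^*$ with $y\in Y_2$.

**Claim 2.** *The words of degree $0$ and length at most $14$ fall into $K_5$ classes, with any two members of a class $\approx$ each other.*

Let $W$ be such a word, of length $n$. For at least $(N/K_4)^n$ choices of $z_1,\dots,z_n$,
$$V_{y_0}^*WV_{y_0}\approx(V_{y_0}^*V_{z_1})(V_{z_1'}^*V_{z_2})\cdots(V_{z_n'}^*V_{y_0}).$$
Call the list of degrees and colours of these $n+1$ brackets a *code* of $W$. Distinct choices give distinct codes. The degrees sum to $0$, so there are at most $K_2^{n+1}N^n$ possible codes. By (3) and $V_{y_0}V_{y_0}^*\approx I$, two words sharing a code are $\approx$ each other.

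A maximal family of words of length $n$ with pairwise disjoint sets of codes has at most $K_2^{n+1}K_4^n$ members. Every such word shares a code with one of them. This proves Claim 2.

### Step 4. Passing to a central extension

Let $\mathcal W$ be the set of words of degree $0$ and length at most $12$. Choose one representative $W_i\in\mathcal W$ from each class meeting $\mathcal W$. By Claim 2 and the pigeonhole principle, there is $Y_3\subset Y_2$ of density
$$\rho\ge K_4^{-1}K_5^{-K_5}\ge1/\exp_3(\varepsilon^{-O(1)})$$
such that, for every $i$, the class of $g_y^*W_ig_y$ is the same for all $y\in Y_3$. Consequently
$$g_yg_{y'}^*\,W\approx W\,g_yg_{y'}^*\qquad(y,y'\in Y_3,\ W\in\mathcal W). \tag{6}$$

By Bogolyubov's lemma, $2Y_3-2Y_3$ contains a Bohr set of radius $1/4$ with at most $\rho^{-2}$ frequencies. Adjoin the frequency $1$. Let $L$ be an even integer between $\frac12N^{\rho^2/10}$ and $N^{\rho^2/10}$. By Dirichlet's principle, some $q\ne0$ has $\|q\xi/N\|\le2L^{-5}$ for all these frequencies $\xi$. We may take $1\le q\le2N/L^5$.

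For each $1\le j\le10L^3$ we have $jq\in2Y_3-2Y_3$. So we can choose a word $U_j=g_{y_1}g_{y_2}^*g_{y_3}g_{y_4}^*$ of degree $jq$ with all $y_i\in Y_3$. Put $C_{j,k}=U_jU_kU_{j+k}^*\in\mathcal W$. By (6), every $U_i$ approximately commutes with every $C_{j,k}$. Hence
$$U_jU_k\approx C_{j,k}U_{j+k},\qquad C_{j,k}C_{j',k'}\approx C_{j',k'}C_{j,k},\qquad C_{i,j}C_{i+j,k}\approx C_{j,k}C_{i,j+k}. \tag{7}$$
For the last relation, both sides are $\approx U_iU_jU_kU_{i+j+k}^*$.

Since $C_{j,k}^*C_{j,k}\approx I$, we may replace each matrix $C_{j,k}(u)$ by its unitary polar factor without affecting (7).

### Step 5. Splitting the extension

Fix $u$. Draw $(t,j,k)$ from $\nu_L$, and choose at random one of the four pairs $(j,k)$, $(t+j,k)$, $(t,j+k)$, $(t,j)$. Apply Lemma 3 to the corresponding random unitary $C_{\cdot,\cdot}(u)$ on $E_u$. Then apply Lemma 4 to the argument of each diagonal entry of the diagonal approximants.

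The errors in the hypotheses are controlled on average over $u$ by (7), and $L\ge1/\varepsilon$. By concavity of the square root, we obtain unitaries $\gamma_u(j)$, all diagonal in one basis of $E_u$, such that
$$\mathbb E_u\mathbb E_{j,k\in[L]}\big\|C_{j,k}(u)-\gamma_u(j)\gamma_u(k)\gamma_u(j+k)^{-1}\big\|\le r^{O(1)}\sqrt\varepsilon.$$
The first relation in (7) gives $U_k(u+jq)\approx U_j(u)^*C_{j,k}(u)U_{j+k}(u)$, as functions of $u$. Define
$$\tilde U_u(j,k)=\big[U_j(u)^*\gamma_u(j)\big]\;\gamma_u(k)\;\big[\gamma_u(j+k)^{-1}U_{j+k}(u)\big] \tag{8}$$
and $\operatorname{err}(k)=\mathbb E_u\mathbb E_{j\in[L]}\|U_k(u+jq)-\tilde U_u(j,k)\|$. Then $\mathbb E_{k\in[L]}\operatorname{err}(k)\le r^{O(1)}\sqrt\varepsilon$.

### Step 6. Returning to $f$

For at least a $1/(2K_4)$ fraction of $y_*\in G$, the set $S=\{k\in[L/2]:y_*+kq\in Y_2\}$ has size at least $L/(4K_4)$. Fix such a $y_*$.

By averaging, choose $k_0\in[L/2]$ with $\mathbb E_{k\in S}\operatorname{err}(k+k_0)\le r^{O(1)}\sqrt\varepsilon$. After discarding at most half of $S$, such a bound holds for every $k\in S$.

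Fix $k_1\in S$ and put $y_1=y_*+k_1q$. For $k\in S$ and $y=y_*+kq$, the word
$$W^{(k)}=g_yg_{y_1}^*U_{k_1+k_0}U_{k+k_0}^*$$
lies in $\mathcal W$. By (5), $V_y\approx W^{(k)}U_{k+k_0}Z$, where $Z=U_{k_1+k_0}^*V_{y_1}$. By Claim 2, after passing to a $1/K_5$ fraction of $S$ we have $W^{(k)}\approx W$ for one fixed $W$. So (5) gives, for each remaining $k$,
$$F(x,y)\approx\big\langle\xi(x-y),\,U_{k+k_0}(x-y)\,\xi'(x)\big\rangle.$$
Here $\xi(u)=W(u)^*\phi_u$ and $\xi'(x)=Z(x-y_*+k_0q)\Theta_0(x)$. These vectors have norm $r^{O(1)}$ and do not depend on $k$.

Now write $(x,y)=(u+y_*,y_*)+q(j+k,k)$ with $u\in G$ and $j\in[L]$. Replace $U_{k+k_0}(u+jq)$ by $\tilde U_u(j,k+k_0)$, and call the resulting inner product $\tilde F_u(j,k)$. By (8), and because $\gamma_u$ is diagonal, $\tilde F_u$ is a sum of at most $r$ products $a(j+k)b(k)c(j)$ with factors of size $r^{O(1)}$.

If $C_0$ is large, then (4) shows that
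$$\operatorname{Re}\mathbb E_{u,j}\,f(x,y)\overline{\tilde F_u(j,k)}\ge1/(2r)\qquad\text{for every }k\in S.$$
Absorb $1_S(k)$ into $b$, and average over $k$ and $y_*$. We obtain $[f]_{q,\Omega_0}\ge1/K_6$, where $\Omega_0=\{(j+k,k):j\in[L],\,k\in[L/2]\}$.

Finally let $M=\lfloor\sqrt L\rfloor$ and $\Omega\subset[-M,M]^2$. The average of a bounded function over $\Omega_0$ differs by $O(M/L)$ from the mean of its averages over the translates $\omega+\Omega$, $\omega\in\Omega_0$. Hence $[f]_{q,\Omega}\ge1/K_6-O(M/L)$. This proves Theorem 2. ∎

## 4. A regularity lemma

If $P$ is collinear, Theorem 1 follows by applying Gowers's bound in Szemerédi's theorem [G1] along a dense line. So let $P=\{v_0=0,v_1,v_2,v_3\}$ be in one of the following cases.

- **Case I.** No three points are collinear. All four indices are called *active*.
- **Case II.** The points $v_1,v_2,v_3$ lie on a line missing $v_0$. Only the index $0$ is active.

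For an active $i$, the three differences $v_j-v_i$ are pairwise non-parallel. For each direction arising in this way, choose one primitive integer linear form vanishing on it. Let $\mathcal L$ be the set of these forms, so $|\mathcal L|\le6$. From now on constants may depend on $P$.

**Grids and labellings.** A *grid* of side $M$ is a set $Q=p+q[M]^2$. We identify it with $[M]^2$, which preserves copies of $P$. A *product set* is a set $\{p\in Q:\ell(p)\in X_\ell\text{ for all }\ell\in\mathcal L\}$.

An *$R$-labelling* is a family of maps $\lambda_\ell:\mathbb Z\to[R]$. Write $\lambda(p)=(\lambda_\ell(\ell(p)))_{\ell\in\mathcal L}$. Let $\pi_\ell$ be the law of $\lambda_\ell(\ell(p))$ for uniform $p\in Q$, and let $\pi=\bigotimes_\ell\pi_\ell$. Given $A\subset Q$, let $\Psi(a)$ be the density of $A$ in the cell $\{\lambda=a\}$, or $0$ if the cell is empty. A *box* is a set $\prod_\ell Z_\ell\subset[R]^{\mathcal L}$.

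**The counting form.** Fix a small $\theta>0$. Put $D=\lfloor\theta M\rfloor$ and $Q_t=(tD,M-tD]^2\cap\mathbb Z^2$. Let $\chi$ be the convolution of $1_{Q_t}$ with the uniform measure on $[-D,D]^2$, where $t=2+\max_i\|v_i\|_\infty$.

Let $\mu(p,d)$ be the probability measure proportional to $\chi(p)(1-|d|/D)_+$, and put
$$\Lambda(f_0,f_1,f_2,f_3)=\mathbb E_\mu\prod_if_i(p+dv_i).$$
Each point $p+dv_i$ lies in $Q_1$, and its law is $O(\theta)$-close in total variation to the uniform law on $Q$.

Embed everything modulo a prime $n\asymp M$, large enough to avoid wrap-around. Let $\|\cdot\|_A$ be the $\ell^1$ norm of the Fourier coefficients. By Cauchy–Schwarz and Parseval, $\|\chi\|_A=O(\theta^{-1})$. The function $(1-|d|/D)_+$ has $A$-norm 1. So the density of $\mu$ on $\mathbb Z_n^3$ has $A$-norm $O(\theta^{-2})$.

Any character of $(p,d)$ is a product of characters of $p+dv_j$ and $p+dv_k$, for any prescribed $j\ne k$. Therefore
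$$|\Lambda(f_0,\dots,f_3)|\le O(\theta^{-2})\max\Big|\mathbb E_{p\in\mathbb Z_n^2,\,d\in\mathbb Z_n}\prod_if_i'(p+dv_i)\Big|, \tag{9}$$
where $f_j',f_k'$ range over modulations of $f_j,f_k$, and the other two functions are unchanged.

**Uniformity.** Let $J_\ell$ be the smallest interval containing $\ell(Q_1)$. A labelling is *$\zeta$-uniform* if
$$\|(1_{\lambda_\ell=a}-\pi_\ell(a))1_{J_\ell}\|_{U^{24}(\mathbb Z_n)}\le\zeta\qquad\text{for all }\ell,a.$$
Suppose this holds. Let $\psi_1,\dots,\psi_m$, $m\le24$, be pairwise independent linear forms, with $\psi_j$ taking values in $J_{\ell_j}$ on the support of a function $W$. Then for any $Z_j\subset[R]$,
$$\Big|\mathbb E\,W\cdot\Big(\prod_j1\big[\lambda_{\ell_j}(\psi_j)\in Z_j\big]-\prod_j\pi_{\ell_j}(Z_j)\Big)\Big|\le24R\zeta\|W\|_A. \tag{10}$$
To see this, telescope, expand $W$ in characters and apply (A). Each character is either a function of one further independent form, or a modulation of an existing factor.

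A *$K$-partition* of a grid of side $M$ is a partition into grids of side at least $M^{1/K}$ and at most $M^{2-1/K}$ singletons.

**Lemma 5.** *Let $\zeta\le\theta$, $K=\exp_3(\theta^{-C})$ and $K'=\exp(\zeta^{-C})$. Suppose $M\ge\exp(K^2+K'^2)$.*

*(a) Suppose $|\Lambda|\ge\theta$ for some bounded functions on $Q$, with a real function $f$ in an active position. Then there are a $K$-partition of $Q$ and product sets $S_{Q'}$ in its parts $Q'$ such that $\sum_{Q'}|\sum_{p\in S_{Q'}}f(p)|\ge|Q|/K$.*

*(b) If a labelling is not $\zeta$-uniform, then there are $\ell$, $a$ and a $K'$-partition such that*
$$\sum_{Q'}\Big|\sum_{p\in Q'}\big(1[\lambda_\ell(\ell(p))=a]-\pi_\ell(a)\big)\Big|\ge|Q|/K'.$$

*Proof.* (a) By (9),
$$\Big|\mathbb E_{p,d}f(p)\prod_{j=1}^3f_j(p+dw_j)\Big|\gg\theta^3$$
with bounded $f_j$ and pairwise non-parallel $w_j$. There is an integer matrix $H$, invertible modulo $n$, sending $w_1,w_2,w_3$ to $(c_1,0),(0,c_2),(c_3,c_3)$ with all $c_j\ne0$. In these coordinates, eliminate $f_3$ by Cauchy–Schwarz. This gives bounded $f_{1,h},f_{2,h}$ with
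$$\mathbb E_{h,x,y,d}\,f(x,y)f(x+h,y+h)\,f_{1,h}(x+c_1d,y)\,f_{2,h}(x,y+c_2d)\gg\theta^6.$$
Substitute $d=d_0-x/c_1-y/c_2$ and fix a suitable $d_0$. The last two factors become functions of $y$ and of $x$, so (1) holds with $\eta\gg\theta^6$.

Let $M_0,q$ be given by Theorem 2, and take $\Omega=H[M']^2$ with $M'=\lfloor cM_0\rfloor$. In the original coordinates, $f$ then correlates, on average over the grids $p+q[M']^2$, with products of three bounded functions of forms in $\mathcal L$. A bounded function is a combination of indicator functions of total weight at most 4. So we may replace these products by product sets, losing a factor of 64.

The grids have diameter $O(M/M_0^2)$. Hence those that meet $Q$ without lying in it contribute $O(M_0^{-2})$, which is negligible. Take a random translate of a periodic tiling of $\mathbb Z^2$ by translates of $q[M']^2$. Keep the tiles inside $Q$, and make the remaining points singletons. Some translate satisfies the conclusion.

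(b) Apply (B) to an offending function $g=(1_{\lambda_\ell=a}-\pi_\ell(a))1_{J_\ell}$, and put $T=\lfloor n^{\gamma/10}\rfloor$. For each progression, of step $s$ say, choose $1\le t\le T^3$ with $\|ts/n\|\le T^{-3}$. Cut the progression into pieces of step $ts$ and length $T^2$, discarding at most $T^5$ points.

Also discard the pieces that wrap around or cross an endpoint of $J_\ell$. In all, $O(n/T)$ points are lost. Each remaining piece $I$ is an integer progression of step $q_I\le n/T^3$ and diameter at most $n/T$.

On $J_\ell$, the fibre size $\omega(z)=|\ell^{-1}(z)\cap Q|$ satisfies $\omega(z)\gg\theta M$ and $|\omega(z)-\omega(z')|=O(|z-z'|+1)$. Therefore
$$\sum_{I\subset J_\ell}\Big|\sum_{z\in I}g(z)\omega(z)\Big|\ge c\theta\gamma M^2-O(M^2/T).$$
For each $I$, tile $\mathbb Z^2$ by translates of $q_I[T]^2$, and keep the tiles inside $\ell^{-1}(I)\cap Q$. A point $p$ of that set is missed only if $\ell(p)$ is among the first or last $O(T)$ terms of $I$, or $p$ is within $n/T^2$ of the boundary of $Q$. So $O(M^2/T)$ points of $Q$ are missed in total. Make them singletons. ∎

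**Lemma 6.** *There are a constant $C$ and, for each small $\theta$, an integer $R\le\exp_4(\theta^{-C})$ with the following property. Put $\zeta=\exp(-(R/\theta)^{20})$. Let $A\subset S\subset Q$, where $S$ is a product set and $Q$ has side $M\ge\exp_8(\theta^{-2C})$. Then all but $3\theta|Q|$ points of $Q$ can be partitioned into $R$-labelled grids $Q'$ satisfying the following conditions.*

1. *The side of $Q'$ is at least $M^{1/\exp_7(\theta^{-C})}$.*
2. *$S\cap Q'=\{\lambda\in Z\}$ for a box $Z$.*
3. *The labelling is $\zeta$-uniform.*
4. *On $Q'$ we have $|\Lambda|\le\theta$ whenever $1_A-\Psi\circ\lambda$ is in an active position and the other functions are bounded.*

We call such grids *good*.

*Proof.* Start with the single grid $Q$ and the two-valued labels defining $S$. With $K$ as in Lemma 5, put $R=2^{1+\lceil K^2/\theta\rceil}$. This fixes $\zeta$ and $K'$.

Let $\mathcal E_1\le1$ be the mean square of the conditional expectation of $1_A$ on the cells of all current grids. Let $\mathcal E_2\le6$ be the mean of $\sum_{\ell,a}\pi_\ell(a)^2$ over the current grids, weighted by size.

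Suppose the non-singleton grids violating condition 4 cover a $\theta$ fraction of $Q$. Apply Lemma 5(a) to each of them, and record the new product sets by adding one bit to each label. By Cauchy–Schwarz and Pythagoras, $\mathcal E_1$ increases by at least $\theta/K^2$.

Otherwise, suppose the non-singleton grids violating condition 3 cover a $\theta$ fraction. Apply Lemma 5(b) to each of them, keeping the labels. Then $\mathcal E_1$ does not decrease, and $\mathcal E_2$ increases by at least $\theta/K'^2$. If neither case occurs, stop.

There are at most $K^2/\theta$ steps of the first kind, so $R$ labels suffice. There are at most $6K'^2/\theta$ consecutive steps of the second kind. Both $K'$ and the total number of steps are at most $\exp_6(\theta^{-O(1)})$, which gives condition 1.

Hence every non-singleton grid in the process has side at least $\exp_8(\theta^{-C})$. So Lemma 5 always applies, and fewer than $\theta|Q|$ singletons are created. Condition 2 holds throughout. ∎

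## 5. Counting and the density increment

Let $\alpha$ be as in Theorem 1. Put $\kappa=\exp(-\alpha^{-C_1})$, with $C_1$ a large constant.

Work in a good grid. As $(\ell,t)$ ranges over the distinct pairs $(\ell,\ell(v_i))$, the forms $\ell(p)+td$ are pairwise independent, and there are at most 24 of them. So (10) gives:

**(★)** Under $\mu$, the joint law of the labels $\lambda_\ell(\ell(p)+td)$ is $O(\theta)$-close to that of independent variables with laws $\pi_\ell$. In particular, for uniform $p$, the law of $\lambda(p)$ is $O(\theta)$-close to $\pi$.

The essential feature of the next lemma is that $\kappa$ depends on neither $R$ nor $\sigma$.

**Lemma 7.** *In a good grid $Q$, put $\sigma=\pi(Z)$ and $\alpha'=\mathbb E_\pi[\Psi\mid Z]$. Suppose that $\alpha'\ge\alpha/2$, that $\theta\le(\kappa\sigma)^{10}$, and that*
$$\big|\mathbb E_\pi[(\Psi-\alpha')1_{Z'}\mid Z]\big|\le\kappa\qquad\text{for every box }Z'\subset Z. \tag{11}$$
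*Then $\Lambda(1_A,1_A,1_A,1_A)\ge\kappa\sigma^4$.*

*Proof.* By convexity, (11) also holds with $1_{Z'}$ replaced by any product of $[0,1]$-valued functions of single coordinates. Note that $\Psi$ vanishes outside $Z$.

**Case I.** By condition 4 and (★), the count equals $\mathbb E\prod_i\Psi(\xi_i)+O(\theta)$. Here $\xi_i=(\xi_{\ell,\ell(v_i)})_{\ell\in\mathcal L}$, and the variables $\xi_{\ell,t}$ are independent with laws $\pi_\ell$.

Condition on the event that every $\xi_i$ lies in $Z$. This event has probability at least $\sigma^4$, and the variables remain independent.

For $j\ne i$, the vectors $\xi_i$ and $\xi_j$ share exactly one variable. So once the variables outside $\xi_i$ are fixed, each other factor depends on a single coordinate of $\xi_i$. By (11), we may replace the factors by $\alpha'$ one at a time, at a cost of $\kappa$ each. The count is therefore at least $\sigma^4(\alpha'^4-4\kappa)-O(\theta)\ge\kappa\sigma^4$.

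**Case II.** Here $\mathcal L=\{\ell_1,\ell_2,\ell_3\}$ with $\ell_i(v_i)=0$. Index labels, laws and the factors of $Z$ by $i$. Write $v_i=v_1+t_iv$, with $v\in\mathbb Z^2$, $t_1=0$ and $\gcd(t_2,t_3)=1$. Then $\ell_i(v)\ne0$ for each $i$.

For $a\in Z_i$ put $f_{i,a}=\chi\,1_A\,1[\lambda_i\circ\ell_i=a]$. Since $\ell_i(p)=\ell_i(p+dv_i)$, condition 4 shows that the count is at least
$$\sum_{a\in Z}\Psi(a)\,\Lambda(1,f_{1,a_1},f_{2,a_2},f_{3,a_3})-\theta. \tag{12}$$

*Smoothing.* We smooth by Bohr sets, as in [Gre]. Put $\varepsilon=\theta^5R^{-3}$. On each line $\{p+tv:t\in\mathbb Z_n\}$, collect the frequencies at which some $f_{i,a}$ has a Fourier coefficient of modulus at least $\varepsilon$, together with the frequency 1. Let $B$ be the Bohr set of radius $\varepsilon$ with these frequencies. Its density is at least $\rho=\varepsilon^{4R/\varepsilon^2}$.

Write $\mathcal Sf(p)=\mathbb E_{t\in B}f(p+tv)$, where $B$ belongs to the line through $p$. On each line, all Fourier coefficients of $f_{i,a}-\mathcal Sf_{i,a}$ are $O(\varepsilon)$. By (9) and the usual Fourier bound for three collinear points, replacing every $f_{i,a}$ by $\mathcal Sf_{i,a}$ changes (12) by $O(R^3\theta^{-2}\varepsilon)=O(\theta)$.

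Let $Z^{i,a}$ be the box $Z$ with its $i$th coordinate fixed to $a$. Put $\beta_{i,a}=\pi(Z^{i,a})=\sigma\,\pi_i(a\mid Z_i)$. Then $f_{i,a}\le\beta_{i,a}+E$, where $E=\chi\cdot(1[\lambda\in Z^{i,a}]-\beta_{i,a})$. Expanding and applying (10), with $W$ the product of the four copies of $\chi$, gives
$$\mathbb E_{p,s,t}\,E(p)E(p+sv)E(p+tv)E(p+(s+t)v)=O(R\theta^{-4}\zeta).$$
The twelve forms involved are pairwise independent because $\ell_i(v)\ne0$.

The left side is the mean over lines of $\sum|\widehat E|^4$. On each line, $\|\mathcal SE\|_2\le\rho^{-1/2}\max|\widehat E|$. By the choice of $\zeta$, it follows that $\|\mathcal SE\|_{L^1(\mathbb Z_n^2)}\le\varepsilon$. So at a further cost of $O(\theta)$, we may replace $\mathcal Sf_{i,a}$ in (12) by $g_{i,a}=\min(\mathcal Sf_{i,a},\beta_{i,a})$.

For fixed $(p,d)$, apply (11) to the $[0,1]$-valued functions $a\mapsto g_{i,a}(p+dv_i)/\beta_{i,a}$, omitting labels of probability zero. With $g_i=\sum_ag_{i,a}$, this gives
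$$\sum_{a\in Z}\Psi(a)\prod_ig_{i,a_i}(p+dv_i)\ge\alpha'\prod_ig_i(p+dv_i)-\kappa\sigma^3.$$
Each $g_i$ is within $R\varepsilon$ of $\mathcal S(\chi1_A)$ in $L^1$. Put $h=g_1/\sigma$, which takes values in $[0,1]$. The count is then at least
$$\sigma^3\big(\alpha'\Lambda(1,h,h,h)-\kappa\big)-O(\theta). \tag{13}$$
Smoothing preserves mass and moves it by $O(\varepsilon n)\le D$. So $h$ is supported in $Q$, and by (★), $\mathbb E_Qh\ge\alpha/4$.

*Varnavides averaging.* Let $k\le\exp(\alpha^{-O(1)})$ be given by (C) for density $\alpha/20$. Choose $p\in Q$ and $1\le d'\le D/(2k)$ uniformly at random. With probability at least $\alpha/10$, we have $h(p+xd'v)\ge\alpha/20$ for at least $\alpha k/20$ values $x\in[k]$. Hence there are fixed $x\in[k]$ and $0<|y|\le k$ with
$$\mathbb E_{p,d'}\prod_{i=1}^3h\big(p+(x+t_iy)d'v\big)\gg\alpha^4/k^2.$$
Put $d=yd'$ and $p'=p+xd'v-dv_1$, so that the three points are $p'+dv_i$. Outside an event of probability $O(\theta)$ we have $\chi(p')=1$, and there the law of $(p',d)$ is at most $O(k)\mu$. Thus $\Lambda(1,h,h,h)\gg\alpha^4/k^3$. For large $C_1$, the quantity (13) is at least $\kappa\sigma^4$. ∎

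**Proposition 8.** *Let $A\subset S\subset Q$, where $S$ is a product set of density at least $\delta$ in a grid $Q$ of side $M\ge\exp_8((\kappa\delta)^{-C})$. Suppose that $|A|=\alpha_1|S|$ with $\alpha_1\ge\alpha$, and that $A$ contains no copy of $P$.*

*Then there are a grid $Q'\subset Q$ of side at least $M^{1/\exp_7((\kappa\delta)^{-C})}$ and a product set $S'\subset Q'$ such that*
$$|S'|\ge\kappa^3\delta|Q'|,\qquad|A\cap S'|\ge(\alpha_1+\kappa/100)|S'|.$$

*Proof.* Apply Lemma 6 with $\theta=(\kappa\delta)^{40}$. Put $\alpha_2=\alpha_1-\kappa/200$, so that $|A|-\alpha_2|S|\ge\kappa\delta|Q|/200$. Points outside good grids contribute at most $3\theta|Q|$ to the left side. So some good grid $Q'$ has
$$|A\cap Q'|\ge\alpha_2|S\cap Q'|+\kappa\delta|Q'|/400.$$
In this grid, (★) gives $\alpha'\sigma\ge\alpha_2\sigma+\kappa\delta/800$. Thus $\alpha'\ge\alpha_2$ and $\sigma\ge\kappa\delta/800$.

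Only $d=0$ contributes to $\Lambda(1_A,1_A,1_A,1_A)$, so this count is at most $1/D<\kappa\sigma^4$. By Lemma 7, (11) fails for some box.

That box, together with the boxes obtained by complementing some of its factors, partitions $Z$ into at most 64 boxes. The function $\Psi-\alpha'$ has mean zero on $Z$. So one of these boxes, $Z'$, has
$$\mathbb E_\pi[(\Psi-\alpha')1_{Z'}\mid Z]\ge\kappa/64.$$
Hence $\pi(Z')\ge\kappa\sigma/64$ and $\mathbb E_\pi[\Psi\mid Z']\ge\alpha'+\kappa/64$. By (★), the product set $S'=\{\lambda\in Z'\}$ has the required properties. ∎

**Proof of Theorem 1.** Suppose that $A$ contains no copy of $P$. Start with $S=Q=[N]^2$ and apply Proposition 8 repeatedly, replacing $A$ by $A\cap S'$ each time.

During the first $\lceil100/\kappa\rceil$ steps we have $\delta\ge\kappa^{O(1/\kappa)}$, and so $(\kappa\delta)^{-C}\le\exp_2(\alpha^{-O(1)})$. Over all these steps, the logarithm of the side length is divided by at most $\exp_9(\alpha^{-O(1)})$. Each step needs side length at least $\exp_{10}(\alpha^{-O(1)})$.

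So if $N\ge\exp_{10}(\alpha^{-C})$ with $C$ large enough, all these steps can be carried out. The relative density of $A$ then exceeds 1, a contradiction. ∎

**Remark.** One may require $d>0$ in Theorem 1. Apply the theorem to a centrally symmetric subset $A\cap(t-A)$, which has density at least $\alpha^2/4$ for some $t\in\mathbb Z^2$.
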